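\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Zs}{\mathcal Z}
\newcommand{\Cs}{\mathcal C}
\newcommand{\Ms}{\mathcal M}
\newcommand{\Ls}{\mathcal L}
\newcommand{\Us}{\mathcal U}

\title{Convex surfaces with nonuniformly hyperbolic geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

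\begin{abstract}
We construct $C^\infty$ metrics of positive curvature on the two-sphere whose geodesic flows have nonzero Lyapunov exponents on all but an arbitrarily small part of the unit tangent bundle. In particular, there are smooth strictly convex surfaces in $\R^3$ whose geodesic flows have positive metric entropy. For these flows the geometric potential has an absolutely continuous Bernoulli equilibrium measure, and the pressure function has a first-order phase transition at $t=1$. The surfaces are long ovaloids with a random, time-independent perturbation of one cap.
\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow of a closed surface of negative curvature is an Anosov flow. The sphere admits no Anosov geodesic flow, just as it admits no Anosov diffeomorphism, and the smooth realization problem asks how much hyperbolic behavior can be had in spite of such obstructions. For diffeomorphisms, A.~Katok \cite{Ka} constructed smooth Bernoulli maps with nonzero Lyapunov exponents on every surface, and M.~Gerber and A.~Katok \cite{GK} constructed such maps conjugate to any pseudo-Anosov homeomorphism. For geodesic flows the corresponding result is due to V.~Donnay \cite{Do} and to K.~Burns and M.~Gerber \cite{BG}.

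\begin{theorem*}
The two-sphere carries a smooth Riemannian metric whose geodesic flow is ergodic and has nonzero Lyapunov exponents almost everywhere.
\end{theorem*}

These metrics are negatively curved outside a few specially shaped caps, and the hyperbolicity comes from the negatively curved part. It is an old question whether a metric of \emph{positive} curvature on the sphere can have a geodesic flow with positive metric entropy; see \cite{BM} for this circle of problems. Equivalently, one asks whether the geodesics of a smooth ovaloid in $\R^3$ can be chaotic on a set of positive volume.

The question has a thermodynamic form. D.~Veconi \cite{Ve} developed the thermodynamic formalism of the geometric $t$-potentials for the Gerber--Katok maps, following the treatment of the Katok map in \cite{PSZ}. He found a phase transition at $t=1$, where a smooth equilibrium measure of positive entropy coexists with equilibrium measures having zero exponents. In those examples the smooth measure is known in advance to be hyperbolic, because the construction supplies invariant cones. For a convex surface the existence of such an equilibrium measure is the whole difficulty.

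Several weaker statements are known. G.~Knieper and H.~Weiss \cite{KW} found positively curved spheres with positive topological entropy, and G.~Contreras and G.~Paternain \cite{CP} showed that positive topological entropy is $C^2$ generic on the sphere. These results produce horseshoes, which have zero volume. D.~Burago and S.~Ivanov \cite{BI} obtained positive metric entropy for Finsler perturbations of round spheres of higher dimension. Among area preserving maps, P.~Berger and D.~Turaev \cite{BT} created positive metric entropy near any nonhyperbolic periodic point. For the standard map with a large parameter, A.~Blumenthal, J.~Xue and L.-S.~Young \cite{BXY} proved positivity of the exponent in the presence of noise that is drawn afresh at every step. Positivity without noise has recently been proved in the preprints \cite{OA} and \cite{Sl}.

In this paper, we answer the question affirmatively. Theorem~\ref{main} gives $C^\infty$ metrics of positive curvature on the sphere whose geodesic flows have nonzero Lyapunov exponents on a set of Liouville measure as close to one as we please. As a corollary, these flows have an absolutely continuous Bernoulli equilibrium measure and a phase transition at $t=1$ of the kind found in \cite{Ve}.

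Our surfaces are long tubes closed by two caps, one of which is not rotationally symmetric. As in the stadium of Bunimovich \cite{Bu}, the long part produces a strong shear. The return map then resembles a standard map with a large parameter, and it expands tangent vectors for a long but finite time. To make the expansion last forever, we add to the metric a small random function with independent components at all spatial scales. That a little randomness prevents the cancellation of expansion is the principle behind \cite{LY} and \cite{BXY}. Perturbing a single map with many independent coefficients, and using the distance from a point to the rest of its orbit, follows V.~Kaloshin and B.~Hunt \cite{KH}. Mean losses of growth at different time scales also play a central part in \cite{Sl}. Three features of our problem call for new arguments:
\begin{itemize}
\item The metric is chosen once, so a geodesic that comes back meets the same perturbation again. We must prove that expanding geodesics rarely come back very close to themselves, at time scales where we do not yet know that they expand.
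\item A perturbation of the metric is localized on the surface and not in the phase space. It acts on all geodesics through a small disc, whatever their directions.
\item The flow is reversible, so a geodesic might retrace its own path backwards. We exclude this by using only metrics $dr^2+G(r,\theta)^2d\theta^2$. Their meridians are geodesics, and they separate the two senses of rotation, as the diameters do in a billiard table of constant width \cite{Kn}.
\end{itemize}

The paper is organized as follows. Section 2 recalls the facts we use. In Section 3 we construct the metrics and their return maps, and in Section 4 we state the main results. Section 5 studies the effect of one random term on an orbit that meets it only once. In Section 6 we find a range of time scales on which the growth of the derivative is nearly additive. Section 7 contains the recurrence estimate, and Section 8 the proofs of the main results.

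\section{Preliminaries}

Let $\varphi^t$ be the geodesic flow of a smooth closed surface, and let $\mu$ be the normalized Liouville measure on the unit tangent bundle. The limit $\chi(v)=\lim_{t\to\infty}t^{-1}\log\|D\varphi^t_v\|$ exists for almost every $v$, and the Lyapunov exponents transverse to the flow are $\pm\chi(v)$. For an area preserving map $f$ we likewise write $\chi(f,z)=\lim_{n\to\infty}n^{-1}\log\|Df^n_z\|$.

\begin{proposition}[see \cite{Pe,KB}]\label{pesin}
The metric entropy of the geodesic flow is $h_\mu=\int\chi\,d\mu$. Up to a null set, $\{\chi>0\}$ is a union of at most countably many ergodic components of positive measure, and the flow is Bernoulli on each of them.
\end{proposition}

\begin{proposition}[see \cite{Ni}]\label{weyl}
Every $C^\infty$ metric of positive curvature on the two-sphere is induced by a $C^\infty$ embedding onto a strictly convex surface in $\R^3$.
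\end{proposition}

Let $\T=\R/2\pi\mathbb Z$. We consider metrics
\[
dr^2+G(r,\theta)^2\,d\theta^2,\qquad (r,\theta)\in(0,A)\times\T,
\]
where $G>0$ is smooth, $G=\sin r$ near $r=0$, and $G=\sin(A-r)$ near $r=A$. Such a metric extends smoothly to the sphere, and its curvature is $-G_{rr}/G$. Its geodesic flow has Hamiltonian $H=\frac12(\dot r^2+G^{-2}p^2)$, where $p=G^2\dot\theta$ is the angular momentum. Along geodesics of unit speed,
\begin{equation}\label{momentum}
|p|\le G\qquad\text{and}\qquad \dot p=-\tfrac12\,p^2\,\partial_\theta(G^{-2}).
\end{equation}
In particular, \emph{the sign of $p$ is constant along every geodesic}, whatever the dependence of $G$ on $\theta$.

We will also use the discrete maximal inequality. If $x_0,\dots,x_{k-1}\ge0$ and $a>0$, then
\begin{equation}\label{maximal}
\#\{\,i\le k:\ x_{i'}+\dots+x_{i-1}>a(i-i')\text{ for some }i'<i\,\}\le a^{-1}(x_0+\dots+x_{k-1}).
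\end{equation}

\section{Random convex metrics}

Fix $0<r_0<r_1<r_2<\pi/2$. Put $c=\sin r_1$, and fix $c'$ with $c<c'<\sin r_2$. We call $\Cs=\{r\le r_2\}$ the \emph{cap} and $\Zs=\{r_0<r<r_1\}$ the \emph{zone}. Fix a smooth function $\beta(r)\ge0$ that is positive exactly on $(r_0,r_1)$, and a smooth function $\zeta\ge0$ on $\R^2$ that is positive exactly on $\{|x|<3\}$. The letter $C$ denotes constants that depend only on these choices.

Let $A$ be large. Choose a smooth function $G_A\le1$ on $[0,A]$ with
\[
G_A(r)=\sin r\ \text{ for }r\le r_2,\qquad G_A(A-r)=G_A(r),\qquad G_A''<0\ \text{ on }(0,A).
\]
We measure distances in $\Zs$ in the coordinates $x=(r,\theta)$. For $j\ge1$, let $Q_j$ be a maximal $e^{-j}$-separated subset of the set of points of $\Zs$ at distance at least $4e^{-j}$ from $\partial\Zs$. Put
\[
a_j=A^{-1}\exp\big(-j\,[\,100+\log\log(3+j/A)\,]\big).
\]
Let $\omega=(\Pi_{j,q})_{j\ge1,\,q\in Q_j}$ be a family of polynomials on $\R^2$ of degree at most four, all of whose coefficients are independent and uniformly distributed in $[-1,1]$. We say that $\Pi_{j,q}$ has \emph{level} $j$, and we write $\mathbb P$ and $\mathbb E$ for probability and expectation with respect to $\omega$. Define
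\[
\psi_\omega(x)=\sum_{j\ge1}\sum_{q\in Q_j}a_j\,(\zeta\,\Pi_{j,q})\big(e^j(x-q)\big).
\]
The terms of each level have bounded overlap, and $\sum_ja_je^{kj}<\infty$ for every $k$. So $\psi_\omega$ is $C^\infty$, it vanishes outside $\Zs$, and $\|\psi_\omega\|_{C^{10}}\le C/A$. Our metric is $g_\omega=dr^2+G^2d\theta^2$, where
\begin{equation}\label{metric}
G^{-2}=G_A^{-2}+\frac{\beta(r)\cos\theta}{\log A}+\psi_\omega .
\end{equation}
On the cap, $g_\omega$ tends to the round metric in $C^{10}$ as $A\to\infty$, uniformly in $\omega$. Outside $\Zs$ it has curvature $-G_A''/G_A$. Hence \emph{for large $A$, every $g_\omega$ has positive curvature}. Moreover $G$ increases with $r$ on $\Cs$, so $G<c$ on $\Zs$.

We use $(\theta,p)$ as coordinates for the unit vectors that enter the cap, and also for those that leave it. Set
\[
X=\T\times[0,c],\qquad \hat X=\T\times[-c',c'].
\]
Geodesics with $|p|\ge c$ do not meet $\Zs$, so $p$ is constant along them. Geodesics with $|p|\le c'$ cross $\partial\Cs$ uniformly transversally. Their passage through the cap defines an area preserving diffeomorphism $S_\omega$ of $\hat X$. For the round cap this map is $(\theta,p)\mapsto(\theta+2\vartheta(p),p)$ for some function $\vartheta$, with $2\vartheta$ smooth modulo $2\pi$. The trip to the other end of the surface and back defines the map
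\[
T(\theta,p)=(\theta+\Theta(p),p),\qquad \Theta(p)=2\vartheta(p)+2\int_{r_2}^{A-r_2}\frac{p\,dr}{G_A\sqrt{G_A^2-p^2}} .
\]
The $p$-derivative of the integrand is $G_A(G_A^2-p^2)^{-3/2}\ge1$. So $\Theta'\ge A$, and the first few derivatives of $\Theta$ are at most $CA$ in absolute value.

The return map is $f_\omega=T\circ S_\omega$. By \eqref{momentum} it preserves $X$, and the return time lies between $A$ and $CA$. Put
\[
\Lambda=3\log A .
\]
Then $\|Df_\omega^{\pm1}\|\le CA$, and the first and second derivatives of $f_\omega^{\pm1}$ are bounded by $e^\Lambda$.

\begin{lemma}\label{variation}
Let $S$ be the passage map of a metric that is $C^{10}$ close to the round one on $\Cs$. Let $S_\psi$ be the passage map obtained by adding to $G^{-2}$ a $C^8$ small function $\psi$ that vanishes outside $\Zs$. Then $\psi\mapsto S^{-1}\circ S_\psi$ is twice differentiable from $C^8$ to $C^2$, with uniformly bounded derivatives. Its derivative at $0$ takes $\psi$ to the vector field $(\partial_p\Ms_\psi,-\partial_\theta\Ms_\psi)$, where
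\[
\Ms_\psi(z)=\frac12\int\psi\,p^2,
\]
the integral being taken with respect to arclength along the unperturbed geodesic arc in $\Cs$ that begins at $z$.
\end{lemma}

\begin{proof}
The first assertion is the smooth dependence of solutions of differential equations on parameters. For the second, use as symplectic coordinates the entry point $(\theta,p)$ of the unperturbed orbit, the time since entry, and the energy. The perturbation of the Hamiltonian is $H_1=\frac12\psi p^2$. The first two coordinates change with velocity $(\partial_pH_1,-\partial_\theta H_1)$, and we integrate this along the arc.
\end{proof}

Let $\Leb$ denote normalized area on $X$. The next proposition is the finite-time expansion from which we start.

\begin{proposition}\label{finite-time}
For every fixed $k\ge1$, uniformly in $\omega$,
\[
\liminf_{A\to\infty}\frac1{k\log A}\int_X\log\|Df_\omega^k\|\,d\Leb\ge1 .
\]
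\end{proposition}

\begin{proof}
Let $0<p<c$. The great circle entering the round cap at $(\theta,p)$ meets $\Zs$. It is symmetric about the meridian $\theta+\vartheta(p)$, and inside the cap its longitude differs from that of this meridian by less than $\pi/2$. Hence, for the round metric and $\psi=\beta\cos\theta$,
\[
\Ms_\psi(\theta,p)=M(p)\cos(\theta+\vartheta(p))\qquad\text{with }M(p)>0 .
\]
By Lemma~\ref{variation}, the entries $s_{ii'}$ of $DS_\omega$ are bounded, and
\[
s_{21}=\frac{M(p)\cos(\theta+\vartheta(p))}{\log A}+O\big((\log A)^{-2}\big).
\]
So the set $X_0=\{|s_{21}|\ge(\log A)^{-3/2}\}$ has measure $1-o(1)$, uniformly in $\omega$. At a point of $X_0$, take a vector $v$ with $|v_2|\le A^{-1/2}|v_1|$. The second component of $DS_\omega v$ has absolute value between $\frac12(\log A)^{-3/2}|v_1|$ and $C|v_1|$. Since $\Theta'\ge A$, the vector $v'=Df_\omega v$ satisfies
\[
|v'_1|\ge\tfrac14A(\log A)^{-3/2}|v_1|,\qquad |v'_2|\le A^{-1/2}|v'_1| .
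\]
Thus $\log\|Df^k_\omega\|\ge k(1-o(1))\log A$ on $\bigcap_{i<k}f_\omega^{-i}X_0$, a set of measure $1-o(1)$. Elsewhere the integrand is nonnegative.
\end{proof}

\section{Main results}

\begin{theorem}\label{main}
For every $\epsilon>0$ there is a $C^\infty$ metric of positive curvature on the two-sphere whose geodesic flow satisfies
\[
\mu\{\chi>0\}>1-\epsilon .
\]
This metric is induced by a smooth strictly convex surface in $\R^3$. Its geodesic flow has positive metric entropy, and it is Bernoulli on an ergodic component of positive Liouville measure.
\end{theorem}

Most of the metrics of Section 3 have these properties, once $r_1$ is close to $\pi/2$ and $A$ is large. This is a consequence of the following statement about the return maps.

\begin{theorem}\label{random}
The exponents of the maps $f_\omega$ satisfy
\[
\lim_{A\to\infty}\ \mathbb E\int_X\Big|\frac{\chi(f_\omega,z)}{\log A}-1\Big|\,d\Leb(z)=0 .
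\]
\end{theorem}

The \emph{geometric pressure} of the flow is
\[
P(t)=\sup_{\mu'}\Big(h_{\mu'}-t\int\chi\,d\mu'\Big),
\]
where $\mu'$ ranges over the invariant probability measures. A measure that attains the supremum is an \emph{equilibrium measure} for the geometric $t$-potential.

\begin{corollary}\label{thermo}
For the metrics constructed in the proof of Theorem~\ref{main}, the following hold.
\begin{enumerate}
\item At $t=1$ there is an absolutely continuous Bernoulli equilibrium measure with positive entropy, and there is also an equilibrium measure with zero exponents.
\item We have $P(t)=0$ for $t\ge1$, and $P(t)\ge(1-t)h_\mu$ for $t<1$. In particular, $P$ is not differentiable at $t=1$.
\end{enumerate}
\end{corollary}

\begin{remark}
Our flows are not ergodic, since the sign of $p$ is preserved and the region $\{|p|>c\}$ is integrable. We do not decide whether an ergodic geodesic flow can have positive curvature. The curvature of our examples is far from pinched, and the proof does not give real-analytic metrics.
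\end{remark}

\section{Dynamics near a random term}

Let $\Prob=\mathbb P\times\Leb$, and let $\Ex$ be the corresponding expectation. Throughout Sections 5--7, $F$ denotes either $f_\omega$ or $f_\omega^{-1}$, and every statement holds for both choices. We write $z_t=F^tz$ for $t\in\mathbb Z$. The measure $\Prob$ is invariant under the shift of time $(\omega,z)\mapsto(\omega,Fz)$. Put
\[
b(s,t)=\log\|DF^{t-s}(z_s)\|,\qquad \gamma(s,t)=\frac{b(s,t)}{|t-s|} .
\]
The function $b$ is subadditive, and $0\le\gamma\le\Lambda$. Since the derivatives have determinant one, $b(s,t)=b(t,s)$. The mean growth rates
\[
\lambda_k=\Ex\,\gamma(0,k)
\]
do not increase along the powers of two, and by the subadditive ergodic theorem they converge to $\Ex\,\chi(f_\omega,z)$. Our goal is to show that they decrease very little from $k=2^N$ to $k=2^{2N}$.

Let $N$ be an even integer, larger than a constant that does not depend on $A$. Let $K$ be the power of two with $N^{1/20}\le K<2N^{1/20}$. Let $m$ be a power of two with
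\begin{equation}\label{range}
2^{N/2}\le m,\qquad 2K^{45}m\le2^N;
\end{equation}
it will be specified in Lemma~\ref{plateau}. We use the time scales
\[
m\ \ll\ \ell=K^5m\ \ll\ L=K^{45}m\ \ll\ n=2^{2N}\le m^4,
\]
the growth rate $\kappa=\Lambda/K$, and the distances
\[
\rho=e^{-\Lambda m}\ \gg\ \delta=e^{-u}\ \gg\ \delta'=e^{-u'},\qquad\text{where }u=K^2\Lambda m,\quad u'=K^3\Lambda m .
\]

\begin{definition}
Time $t$ is \emph{$d$-isolated} in an interval $I\ni t$ if $|z_k-z_t|\ge d$ for all $k\in I\setminus\{t\}$.
\end{definition}

Let $\Gamma(z)$ be the geodesic arc in $\Cs$ that is traversed between $z$ and $F(z)$. Our first lemma says that at an isolated time there is a random term that no other nearby time sees, and that this term randomizes both the orbit and its derivative.

\begin{lemma}\label{resample}
Let $w\in\{u,u'\}$, $j=\lceil2w\rceil$ and $\eta=a_je^{-10j}$. Then $\eta\ge e^{-Kw/10}$. If $\rho\le p(z)\le c-\rho$, there are points $q_1,\dots,q_{4n}\in Q_j$, depending measurably on $z$ and on the polynomials of levels other than $j$, with the following properties.
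\begin{enumerate}[label=\emph{(\alph*)}]
\item Suppose that $s\le0<t$, that $t-s\le3n$, and that time $0$ is $e^{-w}$-isolated in $[s,t]$. Then for some $i$, none of the arcs $\Gamma(z_k)$ with $k\in[s,t]\setminus\{0\}$ meets the closed disc of radius $3e^{-j}$ about $q_i$.
\item Fix $i$ and all polynomials other than $\Pi=\Pi_{j,q_i}$. Let $F_0$ be the map corresponding to $\Pi=0$, and write
\[
F=F_0\circ h,\qquad y=h(z),\qquad Dh(z)=e^Y,\quad Y\in\mathfrak{sl}_2(\R).
\]
The distribution of $(y,Y)$ is at most $C$ times an average of uniform distributions on products of balls $B(y_0,\eta)\times B(Y_0,\eta)\subset\hat X\times\{\|Y\|\le\frac12\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{range} we have $j/A\le2^N$. Hence $\log(1/\eta)\le Cw\log N\le Kw/10$. Note also that $e^{j}$ exceeds any fixed power of $\rho^{-1}$, of $A$ and of $n$.

Consider the arc $\Gamma(z)$ for the metric in which all terms of level $j$ have been deleted. It enters $\Zs$ with $\dot r^2=1-p^2/c^2\ge\rho$. Since $|\ddot r|\le C$ in $\Zs$, the part of the arc at arclength between $\rho$ and $2\rho$ from this entry stays at distance at least $\rho^2$ from $\partial\Zs$. Choose $4n$ equally spaced points on this part, and let $q_i\in Q_j$ be within $e^{-j}$ of the $i$th point. Restoring any of the terms of level $j$ moves the arc by much less than $e^{-j}$. So the arc still passes within $2e^{-j}$ of each $q_i$. By \eqref{momentum}, $p\ge\rho/C$ along the whole arc.

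\smallskip
(a) Suppose that $\Gamma(z_k)$ meets two of the discs. It then passes within $5e^{-j}$ of two points of $\Gamma(z_0)$ whose distance is between $\rho/(Cn)$ and $C\rho$. The cap is close to a round cap smaller than a hemisphere, so the portions of both arcs between these places are short geodesic segments. Their directions therefore agree up to sign, with an error of at most $Cn\rho^{-1}e^{-j}$. The directions cannot be opposite, because $p\ge0$ on one arc and $p\ge\rho/C$ on the other. Following both geodesics to the section, we get
\[
|z_k-z_0|\le CAn\rho^{-1}e^{-j}<e^{-w},
\]
contrary to the hypothesis. So each of at most $3n$ arcs meets at most one of the $4n$ discs.

\smallskip
(b) Let $\Ms_\Pi(z')$ be the integral of $\frac12p^2a_j(\zeta\Pi)(e^j(x-q_i))$ along the arc $\Gamma(z')$ of the metric with $\Pi=0$. The perturbing function has $C^8$ norm at most $Ca_je^{8j}$. By Lemma~\ref{variation},
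\begin{equation}\label{jet}
(y-z,\,Y)=\Ls\Pi+E(\Pi),\qquad \|DE\|\le a_j^2e^{20j}\le\eta/10 .
\end{equation}
Here $\Ls\Pi\in\R^2\times\mathfrak{sl}_2(\R)$ consists, up to sign, of the value and the derivative at $z$ of the Hamiltonian vector field of $\Ms_\Pi$. If $F=f_\omega^{-1}$, we obtain this by inverting the map in Lemma~\ref{variation} and conjugating it by $F_0^{-1}$, which costs a fixed power of $A$.

We claim that $\Ls$ has a right inverse of norm at most $\eta^{-1}$. Magnify the coordinates by $e^j$ about $q_i$. After a rigid motion we obtain coordinates $(x_1,x_2)$ in which $\Gamma(z)$ is tangent to the $x_1$-axis at the origin, and the center of the support of $\zeta$ is within distance $2$ of the origin. Parametrize the nearby geodesics by their value and slope $\alpha=(\alpha_0,\alpha_1)$ at $x_1=0$. They are graphs $x_2=\alpha_0+\alpha_1x_1+O(e^{-j})$. Consequently, in the $C^2$ sense near $\alpha=0$,
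\begin{gather*}
\Ms_\Pi=a_je^{-j}\big(W(\alpha_1)\,\mathcal R_\Pi(\alpha)+O(e^{-j})\big),\\
\mathcal R_\Pi(\alpha)=\int(\zeta\Pi)(x_1,\alpha_0+\alpha_1x_1)\,dx_1 .
\end{gather*}
The weight $W$ comes from $\frac12p^2$ and from arclength. It is bounded in $C^2$, and $W(0)\ge\rho^2/C$.

Take $\Pi=x_1^{d'}x_2^{d}$ with $0\le d'\le d\le2$. The Taylor expansion of $\mathcal R_\Pi$ begins in degree $d$, with the form
\[
\int\zeta(x_1,0)\,x_1^{d'}(\alpha_0+\alpha_1x_1)^d\,dx_1 .
\]
For fixed $d$ these forms span all forms of degree $d$, because the moment matrix of $\zeta(x_1,0)\,dx_1$ is positive definite. So the map taking $\Pi$ to the $2$-jet of $\mathcal R_\Pi$ at $0$ is onto. By compactness of the set of possible rigid motions, it has a right inverse of norm at most $C$. Dividing a $2$-jet by $W$ costs a factor of at most $C\rho^{-6}$, so the error $O(e^{-j})$ is harmless. Passing between $\alpha$ and the coordinates of $X$ costs at most $A^Ce^{2j}$. The claim follows.

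Now restrict $\Pi$ to an affine $5$-plane orthogonal to $\ker\Ls$. By \eqref{jet}, on this plane $\Pi\mapsto(y-z,Y)$ is $\Ls$ composed with a map whose derivative is within $1/10$ of the identity. So the distribution of $(y,Y)$ is at most $C$ times an average of uniform distributions on translates of an ellipsoid $\mathcal E=\Ls(B(0,C))$. By the claim, $\mathcal E$ contains the set $\mathcal B=B(0,\eta)\times B(0,\eta)$. The uniform distribution on $\mathcal E$ is therefore at most $2^5$ times the convolution of the uniform distributions on $2\mathcal E$ and on $\mathcal B$. Finally, $\mathcal E$ has diameter at most $a_je^{10j}$, so all the balls that occur lie in the stated set.
\end{proof}

Next we show that an expanding orbit segment spreads a small disc along curves of definite length. The following condition is what is needed to linearize the dynamics along the segment.

\begin{definition}
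The time interval $[a,t]$ is \emph{regular with constant $C_0$} if, for all $a\le s\le s'\le t$,
\begin{equation}\label{regular}
2b(a,s)+b(s,s')\le b(a,s')+b(a,t)+C_0\Lambda m-\tfrac12\kappa(t-s).
\end{equation}
\end{definition}

\begin{lemma}\label{spread}
Fix $\omega$, a disc $B\subset\hat X$ of radius $\eta$, and $t\ge1$. Let $\Xi$ be either a constant map or the map $F^{t-k}$ with $50Km\le k\le t$. Let $E$ be the set of $z\in B$ for which $[0,t]$ is regular with constant $21$, $\eta\|DF^t(z)\|\ge\rho^{24}$, and $|F^tz-\Xi(z)|<d$. Then
\[
\mathrm{area}(E)\le Cd\rho^{-24}\,\mathrm{area}(B).
\]
\end{lemma}

\begin{proof}
Let $z\in E$, and put $D=\|DF^t(z)\|$. For $z+v\in B$ with $|v|\le\rho^{24}/D$, set $v_s=F^s(z+v)-F^sz$, working in the universal cover. We claim that
\begin{equation}\label{linear}
|v_s-DF^s(z)v|\le\rho\,|v|\,e^{b(0,s)}\qquad(0\le s\le t).
\end{equation}
Suppose this holds for all $s<s'$. At step $s$ the nonlinear error is at most $e^\Lambda|v_s|^2\le4e^\Lambda|v|^2e^{2b(0,s)}$. By time $s'$ it has grown by a factor of at most $e^{\Lambda+b(s,s')}$. By \eqref{regular}, the total error at time $s'$ is at most
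\[
4e^{2\Lambda}|v|^2\,\rho^{-21}D\,e^{b(0,s')}\sum_{i\ge0}e^{-\kappa i/2}\le12Ke^{2\Lambda}\rho^3|v|\,e^{b(0,s')} .
\]
This proves \eqref{linear} by induction. Taking $s=s'=t-k$ in \eqref{regular} gives $e^{b(0,t-k)}\le\rho^4D$. So for either choice of $\Xi$ we have $|\Xi(z+v)-\Xi(z)|\le2\rho^4D|v|$.

Write $E=E_1\cup E_2$, where $|DF^t(z)e_i|\ge D/\sqrt2$ on $E_i$ and $e_1,e_2$ are the coordinate vectors. Let $z\in E_i$, and let $v$ as above be parallel to $e_i$. By \eqref{linear}, the value of $F^t-\Xi$ changes between $z$ and $z+v$ by an amount between $D|v|/2$ and $2\rho^{24}$. Hence $z+v\in E$ implies $|v|\le4d/D$. Thus, on its line parallel to $e_i$, the point $z$ is the center of an interval of radius $\rho^{24}/D\le\eta$ in which $E$ has relative measure at most $4d\rho^{-24}$. On each line, such intervals cover $E_i$, and we may select a subcover of multiplicity at most two. So $E_i$ meets the line in a set of length at most $C\eta d\rho^{-24}$. The lemma follows from Fubini's theorem.
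\end{proof}

We now combine the two lemmas. The first two estimates below limit recurrence, and the third prevents the cancellation of growth.

\begin{lemma}\label{three}
Let $s\le0<t$ and $t-s\le3n$. Each of the following events has probability at most $e^{-m}$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item Time $0$ is $\delta$-isolated in $[s,t]$, and $|z_s-z_t|<\delta'$.
\item Time $0$ is $\delta'$-isolated in $[s,t]$, the interval $[0,t]$ is regular with constant $20$, $b(0,t)\ge Ku'$, and $|z_s-z_t|<\delta$.
\item Time $0$ is $\delta'$-isolated in $[s,t]$, and $b(s,t)<b(s,0)+b(0,t)-Ku'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We discard the event $p(z)\notin[\rho,c-\rho]$, which has probability at most $C\rho$. Apply Lemma~\ref{resample}, with $w=u$ for (a) and with $w=u'$ for (b) and (c). At the cost of a factor $4n$, we may fix the index $i$ given by part (a) of that lemma. We condition on $z$ and on all polynomials other than $\Pi_{j,q_i}$. On the event in question, $F$ and $F_0$ agree near $z_k$ for all $k\in[s,t]\setminus\{0\}$. Therefore
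\[
z_k=F_0^kz\ \ (s\le k\le0),\qquad z_k=F_0^ky\ \ (1\le k\le t),\qquad DF^t(z)=DF_0^t(y)\,e^Y .
\]
The past orbit, and the derivative along it, are thus determined by the data on which we have conditioned. By Lemma~\ref{resample}(b), at the cost of a factor $C$ we may take $(y,Y)$ to be uniform in a product of balls of radius $\eta$.

In case (a), the point $F_0^ty$ lies in a given disc of radius $\delta'$. As $F_0$ preserves area, this has probability at most $C(\delta'/\eta)^2\le Ce^{-Ku}$.

In case (b), we have $\|e^{\pm Y}\|\le2$. So for the $F_0$-orbit of $y$ the interval $[0,t]$ is regular with constant $21$, and $\eta\|DF_0^t(y)\|\ge1$. The point $F_0^ty$ lies in a given disc of radius $\delta$. By Lemma~\ref{spread}, this has probability at most $C\delta\rho^{-24}$.

In case (c), fix $y$ as well. Then $DF^{t-s}(z_s)=D_+e^YD_-$ with fixed matrices $D_\pm$, where $\|D_-\|=e^{b(s,0)}$ and $\|D_+\|\ge\frac12e^{b(0,t)}$. The singular value decompositions of $D_\pm$ give unit vectors $v_\pm$ such that
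\[
\|D_+e^YD_-\|\ge\|D_+\|\,\|D_-\|\,|\langle v_+,e^Yv_-\rangle| .
\]
So the event forces $|\langle v_+,e^Yv_-\rangle|<2e^{-Ku'}$. The function $Y\mapsto\langle v_+,e^Yv_-\rangle$ has no critical point in $\{\|Y\|\le\frac12\}$, since $\mathrm{SL}_2(\R)$ acts transitively on nonzero vectors. By compactness, the set of such $Y$ has volume at most $Ce^{-Ku'}$. Its probability is at most $C\eta^{-3}e^{-Ku'}\le Ce^{-Ku'/2}$.

In all three cases the total probability is at most $Cn\rho\le e^{-m}$.
\end{proof}

\section{Scales of additive growth}

We say that an interval $I$ is a \emph{dyadic part} of $I'$ if it is obtained from $I'$ by repeated halving. For $I=[s,t]$ we write $\gamma(I)=\gamma(s,t)$. A \emph{block} is an interval $[im,(i+1)m]$ with $i\in\mathbb Z$.

\begin{lemma}\label{plateau}
One can choose $m$ satisfying \eqref{range} so that
\begin{equation}\label{flat}
\Ex\,|\gamma(I)-\gamma(I')|\le K^{-7}\Lambda
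\end{equation}
whenever $I$ is a dyadic part of $I'$ and the lengths of both are powers of two in $[m,2L]$.
\end{lemma}

\begin{proof}
Let $V(k)=\Ex\,\gamma(0,k)^2\in[0,\Lambda^2]$. Let $\gamma$ be the growth rate on an interval of length $2k$, let $\gamma_1,\gamma_2$ be the rates on its halves, and put $\bar\gamma=(\gamma_1+\gamma_2)/2$. Since $0\le\gamma\le\bar\gamma$, we have for $i=1,2$
\[
\tfrac12(\gamma_1^2+\gamma_2^2)-\gamma^2\ \ge\ \tfrac14(\gamma_1-\gamma_2)^2+(\bar\gamma-\gamma)^2\ \ge\ \tfrac12(\gamma_i-\gamma)^2 .
\]
Hence $\Ex(\gamma_i-\gamma)^2\le2(V(k)-V(2k))$.

Put $J=\log_2(2K^{45})\le C\log N$. The range $[2^{N/2},2^N]$ contains at least $N/(3J)$ nonoverlapping ranges $[m,2^Jm]$ with $m$ a power of two. For one of them, $V(m)-V(2L)\le3J\Lambda^2/N$. By the Cauchy--Schwarz inequality, the left side of \eqref{flat} is then at most $3J\Lambda N^{-1/2}$. This is less than $K^{-7}\Lambda$ for large $N$.
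\end{proof}

We fix this $m$ from now on. Let $\Us$ be the event that every block $I\subset[-8\ell,8\ell]$ has $\gamma(I)\ge2\kappa$, and that
\[
b(-8\ell,8\ell)\ge\sum_{I}m\gamma(I)-\Lambda m,
\]
the sum being over these blocks. The event $\Us$ is the same for $f_\omega$ and for $f_\omega^{-1}$.

\begin{lemma}\label{uniform}
We have $\Prob(\{\gamma(0,m)\ge3\kappa\}\setminus\Us)\le C/K$. On $\Us$, every interval $[a,t]\subset[-8\ell,8\ell]$ of length at least $\ell$ is regular with constant $20$ and satisfies $b(a,t)\ge Ku'$.
\end{lemma}

\begin{proof}
There are $16K^5$ blocks. By \eqref{flat}, the rate on each differs from $\gamma(0,m)$ by more than $\kappa$ with probability at most $2K^{-6}$. Also by \eqref{flat}, the nonnegative quantity $\sum_Im\gamma(I)-b(-8\ell,8\ell)$ has expectation at most $16\ell K^{-7}\Lambda$. So it exceeds $\Lambda m$ with probability at most $16K^{-2}$. This proves the first assertion.

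Let $\Sigma(t)$ be the sum of $m\gamma(I)$ over the blocks in $[-8\ell,t]$. On $\Us$, subadditivity shows that $\Sigma(t)-\Sigma(s)-\Lambda m\le b(s,t)\le\Sigma(t)-\Sigma(s)$ when $s\le t$ are multiples of $m$. For arbitrary $s\le t$ in the window, rounding gives
\[
|b(s,t)-(\Sigma(t)-\Sigma(s))|\le3\Lambda m,\qquad \Sigma(t)-\Sigma(s)\ge2\kappa(t-s-m).
\]
Hence
\[
2b(a,s)+b(s,s')-b(a,s')-b(a,t)\le-2\kappa(t-s)+17\Lambda m .
\]
Moreover $b(a,t)\ge2\kappa\ell-5\Lambda m\ge Ku'$, because $\kappa\ell=Ku'$.
\end{proof}

Within the range of scales given by Lemma~\ref{plateau}, recurrence can be controlled without any use of the randomness.

\begin{definition}
Time $t$ is a \emph{short return} if $\gamma(t,t+m)\ge\kappa$ and $|z_{t-k}-z_t|<\delta/\rho$ for some $1\le k\le L$.
\end{definition}

\begin{lemma}\label{short}
The probability that time $0$ is a short return is at most $CK^{-6}$.
\end{lemma}

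\begin{proof}
Put $\bar\gamma=\gamma(0,2L)$. For $0\le i<2L/m$, let $\gamma_i=\gamma(im,(i+1)m)$, and define
\[
\Delta_i=\gamma_i-\frac{b(0,(i+1)m)-b(0,im)}m\ge0,\qquad x_i=|\gamma_i-\bar\gamma|+2\Delta_i .
\]
The average of the $\Delta_i$ equals the average of the $\gamma_i-\bar\gamma$. So by \eqref{flat}, the average of the $x_i$ has expectation at most $3K^{-7}\Lambda$.

Let $t=i_0m$. Suppose that $\bar\gamma\ge3\kappa/4$, and that $x_{i'}+\dots+x_{i_0-1}\le(i_0-i')\kappa/4$ for all $i'<i_0$. If $s\le s'\le t$ are multiples of $m$, then
\[
2b(0,s)+b(s,s')-b(0,s')-b(0,t)\le-m\sum_{s/m\le i<i_0}(\gamma_i-2\Delta_i)\le-\tfrac12\kappa(t-s).
\]
Rounding $s$ and $s'$ down, we see that $[0,t]$ is regular with constant $5$. By \eqref{flat}, the event $\{\gamma_{i_0}\ge\kappa,\ \bar\gamma<3\kappa/4\}$ has probability at most $4K^{-6}$. We average over the multiples $t$ of $m$ in $[L,2L)$ and apply \eqref{maximal}. This yields one such $t$ with
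\[
\Prob\big(\gamma(t,t+m)\ge\kappa\text{ and }[0,t]\text{ is not regular with constant }5\big)\le CK^{-6}.
\]

Now suppose that $[0,t]$ is regular and that $|z_{t-k}-z_t|<\delta/\rho$ for some $1\le k\le L$. If $k<50Km$, replace $k$ by one of its multiples in $[50Km,100Km]$. In either case we obtain $k\in[50Km,L]$ with
\[
|z_{t-k}-z_t|<d=\delta\rho^{-110K}.
\]
Cover $X$ by finitely many discs of a fixed radius in $\hat X$, and apply Lemma~\ref{spread} for each $\omega$ and each $k$. The probability of the last event is at most $CLd\rho^{-24}\le e^{-m}$. The lemma follows from the invariance of $\Prob$ under the shift of time.
\end{proof}

\section{Recurrence of expanding orbits}

We now pass from the scale $L$ to the much larger scale $n$, where nothing is yet known about the growth of the derivative.

\begin{proposition}\label{isolation}
We have
\[
\Prob\big(\gamma(0,m)\ge3\kappa\text{ and time $0$ is not $\delta'$-isolated in }[-n,n]\big)\le C/K .
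\]
\end{proposition}

Define the backward and forward return times
\[
\sigma(t)=\min\{k\ge1:|z_{t-k}-z_t|<\delta\},\qquad \nu(t)=\min\{k\ge1:|z_{t+k}-z_t|<\delta\},
\]
with $\min\emptyset=\infty$. Define $\sigma'(t)\ge\sigma(t)$ and $\nu'(t)\ge\nu(t)$ in the same way, using $\delta'$ in place of $\delta$. Put $\iota(t)=\min\{\sigma(t),\nu(t)\}$.

The idea of the proof is that Lemma~\ref{three}(b) forces the backward return time to increase along an expanding stretch of orbit. A large increase can happen only rarely. A small increase means that two earlier passages, close to each other in time, were also close in space, and this is a short return. We first estimate the probabilities of these two situations.

\begin{definition}
Time $t$ is a \emph{jump of size $v$}, where $L<v\le n$, if
\[
\iota(t-\ell)\ge v+L\qquad\text{and}\qquad\iota(k)<v\ \text{ for all }k\text{ with }t-6\ell-v<k<t-6\ell .
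\]
Time $t$ \emph{follows a short return} if $\sigma(t)<\infty$ and $t-\sigma(t)$ is a short return.
\end{definition}

\begin{lemma}\label{jumps}
Time $0$ is a jump with probability at most $C/K$. It follows a short return with probability at most $CK^{-6}$.
\end{lemma}

\begin{proof}
Fix $i$ with $L\le2^i<n$, and consider jumps with sizes in $(2^i,2^{i+1}]$. Let $t<t'$ be two of them, of sizes $v$ and $v'$, with $5\ell<t'-t\le2^i$. Then $t'-6\ell-v'<t-\ell<t'-6\ell$, and so
\[
v+L\le\iota(t-\ell)<v' .
\]
Hence, among $2^i$ consecutive times, there are at most $2^i/L$ such jumps with mutual distances greater than $5\ell$. There are therefore at most $6\ell\,2^i/L$ such jumps altogether. By the invariance of $\Prob$, time $0$ is one of them with probability at most $6\ell/L$. Summing over at most $2N$ values of $i$ gives $12NK^{-40}\le C/K$.

For the second assertion, suppose that $t_1<t_2<\cdots$ all satisfy $t_i-\sigma(t_i)=0$. The points $z_{t_i}$ lie within $\delta$ of $z_0$. They are $\delta$-separated, by the minimality in the definition of $\sigma$. So there are at most $C$ of them. By the invariance of $\Prob$, the probability that time $0$ follows a short return equals
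\[
\sum_{k\ge1}\Prob\big(\sigma(k)=k\text{ and time $0$ is a short return}\big).
\]
By Lemma~\ref{short}, this is at most $CK^{-6}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{isolation}]
We discard the following events, both for $f_\omega$ and for $f_\omega^{-1}$:
\begin{enumerate}[label=(\roman*)]
\item $\gamma(0,m)\ge3\kappa$, but $\Us$ fails;
\item some multiple of $m$ in $[-7\ell,7\ell]$ is a short return or follows one;
\item one of the events (a), (b) of Lemma~\ref{three} occurs, for some $s$ and $t$, with the origin of time shifted to some point of $[-2n,2n]$;
\item time $0$ is a jump.
\end{enumerate}
By Lemmas~\ref{three}, \ref{uniform}, \ref{short} and \ref{jumps}, their total probability is at most $C/K+Cn^3e^{-m}\le C/K$. Assume that none of them occurs, that $\Us$ holds, and that time $0$ is not $\delta'$-isolated in $[-n,n]$. We derive a contradiction. Replacing $F$ by $F^{-1}$ if necessary, we may assume that
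\[
\sigma'(0)\le n\qquad\text{and}\qquad\sigma'(0)\le\nu'(0).
\]

\smallskip
\textbf{Step 1: Return times are monotone.} If $|t|\le7\ell$ and $\iota(t)\le L$, then a multiple of $m$ within distance $m$ of $t$ is a short return for $F$ or for $F^{-1}$. Here we use $\Us$ and the fact that $F^{\pm1}$ is $e^\Lambda$-Lipschitz. So by (ii),
\begin{equation}\label{noshort}
\iota(t)>L\qquad\text{for }|t|\le7\ell .
\end{equation}
Let $t_0,t\in[-7\ell,7\ell]$ with $t\ge t_0+\ell$, and let $s$ satisfy $t_0-\min\{\sigma'(t_0),2n\}<s\le t_0$. Time $t_0$ is $\delta'$-isolated in $[s,t]$, by the definition of $\sigma'$ and by \eqref{noshort}. By Lemma~\ref{uniform} and (iii), it follows that $|z_s-z_t|\ge\delta$. For $t_0<s<t$ the same inequality follows from \eqref{noshort}. Hence
\[
\sigma(t)>\min\{\sigma'(t_0),2n\}.
\]
Taking $t=0$ shows that $\sigma'(t_0)<\sigma'(0)\le n$ for $t_0\in[-6\ell,-\ell]$. Consequently
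\begin{equation}\label{monotone}
\sigma'(t_0)<\sigma(t)\le\sigma'(t)\qquad\text{whenever }-6\ell\le t_0\le t-\ell\text{ and }t\le0 .
\end{equation}
The same argument, applied to $F^{-1}$, gives
\begin{equation}\label{forward}
\nu(-\ell)>\min\{\nu'(0),2n\}\ge\sigma'(0).
\end{equation}
Put $v=\sigma'(-6\ell)$, so that $L<v\le n$.

\smallskip
\textbf{Step 2: The case $\sigma'(-2\ell)\ge v+L$.} By \eqref{monotone} and \eqref{forward}, both $\sigma(-\ell)$ and $\nu(-\ell)$ exceed $\sigma'(-2\ell)$. So $\iota(-\ell)\ge v+L$. The points $z_{-6\ell-v}$ and $z_{-6\ell}$ are within $\delta'$ of each other. By (iii), no time $k$ strictly between them is $\delta$-isolated in $[-6\ell-v,-6\ell]$. Thus $\iota(k)<v$ for all such $k$. So time $0$ is a jump, contrary to (iv).

\smallskip
\textbf{Step 3: The case $\sigma'(-2\ell)<v+L$.} By \eqref{monotone}, $\sigma'(-4\ell)<\sigma'(-3\ell)$. So there is $t'\in[-4\ell,-3\ell)$ for which the numbers $k_1=\sigma'(t')$ and $k_2=\sigma'(t'+1)$ are different. Let $t$ be the largest multiple of $m$ not exceeding $t'$. Then
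\[
|z_{t-k_i}-z_t|\le\delta'/\rho<\delta\qquad(i=1,2),
\]
so that $\sigma(t)\le\min\{k_1,k_2\}$. By \eqref{monotone}, $\sigma(t)>v$ and $k_i<\sigma'(-2\ell)<v+L$. Hence $k=\max\{k_1,k_2\}-\sigma(t)$ satisfies $1\le k\le L$.

Put $s=t-\sigma(t)$. Both $z_s$ and $z_{s-k}$ are within $\delta$ of $z_t$, so $|z_{s-k}-z_s|<2\delta$. On $\Us$ we have $\gamma(t,t+m)\ge2\kappa$. The map $DF^m$ is Lipschitz with constant at most $\rho^{-3}$, and its norm is at least one. So $\gamma(s,s+m)\ge\kappa$. Thus $s$ is a short return and $t$ follows it, contrary to (ii).
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proposition}\label{step}
There are constants $C$ and $N_0$, independent of $A$, such that for all even $N\ge N_0$,
\[
\lambda_{2^{2N}}\ge\lambda_{2^N}-C\Lambda N^{-1/20}.
\]
\end{proposition}

\begin{proof}
Take $F=f_\omega$, and call a time $t$ \emph{free} if it is $\delta'$-isolated in $[t-n,t+n]$. By Lemma~\ref{three}(c), outside an event of probability at most $Cn^2e^{-m}$, we have
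\[
b(0,t)\ge b(0,s)+b(s,t)-Ku'\qquad\text{for all }0\le s<t\le n\text{ with $s$ free}.
\]
Apply this successively at the free multiples of $\ell$. Since $b\ge0$, we may drop the pieces that are not bounded by two consecutive free multiples. We obtain
\[
b(0,n)\ge\sum_{i}b\big(i\ell,(i+1)\ell\big)-\frac n\ell Ku',
\]
where the sum is over those $0\le i<n/\ell$ for which $i\ell$ and $(i+1)\ell$ are both free. Note that $Ku'/\ell=\Lambda/K$. Dividing by $n$ and taking expectations gives
\[
\lambda_n\ge\lambda_\ell-\Ex\big[\gamma(0,\ell);\ 0\text{ is not free}\big]-\Ex\big[\gamma(0,\ell);\ \ell\text{ is not free}\big]-C\Lambda/K .
\]
By \eqref{flat}, $\gamma(0,\ell)$ differs from each of $\gamma(0,m)$ and $\gamma(\ell,\ell+m)$ by at most $2K^{-7}\Lambda$ in mean. By Proposition~\ref{isolation},
\[
\Ex\big[\gamma(0,m);\ 0\text{ is not free}\big]\le3\kappa+C\Lambda/K .
\]
So both expectations above are at most $C\Lambda/K$. Finally, $\lambda_\ell\ge\lambda_{2^N}$ because $\ell\le2^N$, and $K\ge N^{1/20}$.
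\end{proof}

\begin{proof}[Proof of Theorem~\ref{random}]
Apply Proposition~\ref{step} with $N,2N,4N,\dots$, and add the inequalities. Since $\Lambda=3\log A$, we get
\[
\Ex\,\chi(f_\omega,z)\ge\lambda_{2^N}-CN^{-1/20}\log A .
\]
Let $A\to\infty$ with $N$ fixed, use Proposition~\ref{finite-time}, and then let $N\to\infty$. This shows that
\[
\liminf_{A\to\infty}\frac{\Ex\,\chi(f_\omega,z)}{\log A}\ge1 .
\]
On the other hand, $\chi(f_\omega,z)\le\log(CA)$ for all $\omega$ and $z$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $r_1$ so that $2r_1/\pi>1-\epsilon/2$. If a unit vector makes an angle $\alpha$ with the meridian, then $|p|=G|\sin\alpha|\le|\sin\alpha|$. So the invariant set $\{0<|p|<c\}$ has Liouville measure at least $2r_1/\pi$.

Every geodesic with $0<p<c$ enters the cap infinitely often. On this part of the phase space the flow is therefore the suspension of $f_\omega$ on the interior of $X$, and the Liouville measure is the suspension of area. The return time lies between $A$ and $CA$. Hence the flow has a positive exponent wherever $f_\omega$ does, and the proportion of $\{0<p<c\}$ on which $\chi=0$ is at most
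\[
C\,\Leb\{z\in X:\chi(f_\omega,z)=0\}.
\]
By Theorem~\ref{random}, this quantity is less than $\epsilon/2$ with $\mathbb P$-probability tending to one as $A\to\infty$. The flip $v\mapsto-v$ preserves $\mu$, preserves $\chi$ almost everywhere, and reverses the sign of $p$. So the same bound holds on $\{-c<p<0\}$.

For such $A$ and $\omega$ we have $\mu\{\chi>0\}>1-\epsilon$. The metric $g_\omega$ is smooth and has positive curvature, as shown in Section 3. The remaining assertions follow from Propositions~\ref{pesin} and \ref{weyl}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{thermo}]
By Ruelle's inequality \cite{Ru}, $h_{\mu'}\le\int\chi\,d\mu'$ for every invariant measure $\mu'$. So $P(t)\le0$ for $t\ge1$.

The invariant open set $\{|p|>c\}$ is nonempty, because $\max G_A>c$. On it the flow coincides with the geodesic flow of a surface of revolution, so $\chi=0$ almost everywhere there. The normalized restriction of $\mu$ to this set shows that $P(t)=0$ for $t\ge1$, and it is an equilibrium measure with zero exponents.

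By Pesin's entropy formula \cite{Pe}, the normalized restriction of $\mu$ to a Bernoulli component of $\{\chi>0\}$ is also an equilibrium measure at $t=1$, and its entropy is positive. Finally,
\[
P(t)\ge h_\mu-t\int\chi\,d\mu=(1-t)h_\mu .
\]
So the left derivative of the convex function $P$ at $t=1$ is at most $-h_\mu<0$, while the right derivative is zero.
\end{proof}

\end{document}
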